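\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\slf}{\mathfrak{sl}}

\title[Addition theorems and actions of $\SL_n(\ZZ)$]{Algebraic addition theorems and the birational actions of $\SL_n(\ZZ)$ in dimension $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the birational actions of finite index subgroups of $\SL_n(\ZZ)$, $n\geq 3$, on complex varieties of dimension $n$.
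Up to finite index, such an action either extends to $\SL_n(\CC)$ or is a finite quotient of the linear action on $G^n$, where $G$ is
$\CC^*$ or an elliptic curve (S.~Cantat and J.~Xie treated dimension less than $n$). The group $G$ is recovered from an algebraic
addition theorem. As a consequence, a meromorphic germ $\phi$ of rank $n$ at $0\in\CC^n$ admits an algebraic addition theorem as soon as
$\phi(\gamma u)$ is algebraic over $\CC(\phi(u))$ for all $\gamma\in\SL_n(\ZZ)$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that, for $n\geq 3$, an algebraic symmetry under $\SL_n(\ZZ)$ in $n$ variables always comes from an algebraic group.
Let $\MM_n$ be the field of germs of meromorphic functions at $0\in\CC^n$. Recall that $\phi=(\phi_1,\ldots,\phi_n)\in\MM_n^n$ admits an
\emph{algebraic addition theorem} (AAT) if its coordinates are algebraically independent and $\phi(u+v)$ is algebraic over
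$\CC(\phi(u),\phi(v))$. By a theorem of K.~Weierstrass (see \cite{Hancock}), a germ in one variable admitting an AAT is algebraic over
$\CC(f)$, where $f$ is one of
\begin{equation}\label{list}
u,\qquad e^{cu},\qquad \wp(u).
\end{equation}
E.~Baro, J.~de~Vicente and M.~Otero \cite{BVO} proved that in any dimension such a germ can be traded for a global one whose addition
theorem is rational.

If $f$ is as in \eqref{list} and $\phi(u)=(f(u_1),\ldots,f(u_n))$, then $\phi(\gamma u)$ is algebraic over $\CC(\phi(u))$ for every
$\gamma\in\SL_n(\ZZ)$. The global form of the two transcendental examples is the following.

\medskip

\noindent{\bf Definition.} Let $G$ be $\CC^*$ or an elliptic curve, and let $\gamma\in \SL_n(\ZZ)$ act linearly on $G^n$, either always
through $\gamma$ or always through ${}^t\gamma^{-1}$. Let $A$ be a connected algebraic group isogenous to $G^n$, and let $\mu$ be a finite
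group of automorphisms of $A$ acting by scalars on its Lie algebra. A finite index subgroup of $\SL_n(\ZZ)$ acts on $A/\mu$. We call this a
\emph{Kummer action}.

\medskip

The Zimmer program asks for a description of the actions of lattices such as $\SL_n(\ZZ)$, $n\geq3$, on spaces of small dimension. For
birational actions, J.~D\'eserti \cite{Deserti} dealt with the projective plane. S.~Cantat and J.~Xie \cite{CX} proved that a variety with a
faithful birational action has dimension at least $n-1$, and is rational in case of equality. Dimension $n$ is the first one in which Kummer
actions appear. There, S.~Cantat and A.~Zeghib \cite{CZ} classified the actions by \emph{automorphisms of compact K\"ahler manifolds}, for
all lattices of rank $n-1$ in simple Lie groups. They use the representation on cohomology, which a birational action does not have, and
their setting excludes the monomial action on $(\CC^*)^n$. To our knowledge the birational problem was open, even for $\SL_3(\ZZ)$ in the
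Cremona group of $\PP^3$. Our main result solves it.

\begin{theorem}[Rigidity Theorem]\label{T1}
Let $n\geq 3$ and let a finite index subgroup $\Gamma$ of $\SL_n(\ZZ)$ act by birational maps on an irreducible complex variety $X$ of
dimension $n$. Then the action of some finite index subgroup of $\Gamma$ is
\begin{enumerate}
\item[$(1)$] the restriction of a rational action of the algebraic group $\SL_n(\CC)$, or
\item[$(2)$] birationally conjugate to a Kummer action.
\end{enumerate}
\end{theorem}

In the two corollaries, $n$ and $\Gamma$ are as in the theorem.

\begin{corollary}\label{C2}
Let $\phi\in\MM_n^n$ have non-zero Jacobian determinant, and suppose that $\phi(\gamma u)$ is algebraic over $\CC(\phi(u))$ for each
$\gamma\in\Gamma$. Then $\phi$ admits an AAT. More precisely, $\phi$ is algebraic over $\CC(f(u_1),\ldots,f(u_n))$ for some $f$ as in
\eqref{list}.
\end{corollary}

\begin{corollary}\label{C3}
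Any action of $\Gamma$ on $\CC^n$ by polynomial automorphisms is, on a finite index subgroup, conjugate to a linear action by a polynomial
automorphism.
\end{corollary}

Both numerical hypotheses of the theorem are needed. The group $\SL_2(\ZZ)$ is virtually free, and in dimension $n+1$ the fibre powers of
elliptic surfaces give further actions. We do not classify the actions in higher dimension. For smooth actions on compact real manifolds of
dimension $n$, a classification is conjectured by D.~Fisher and K.~Melnick \cite{FM}.

The proof starts from the $p$-adic method of \cite{CX}, which identifies the action on a small $p$-adic polydisc with an algebraic model.
This identification is transcendental in general: for the monomial action it is the logarithm. Our main step is to recover algebraic
information from it. The rational hyperplanes of the model are algebraic in $X$, because they are fixed by transvections; in two
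exceptional models we deform rational curves instead. A unipotent subgroup preserves infinitely many of them, and so it has an invariant
rational function. Comparing such functions we get either an algebraic map to a homogeneous space or a function of one variable admitting
an AAT. In the second case Weierstrass' theorem provides the group $G$.

Corollary \ref{C2} can be read in terms of the locally Nash groups of \cite{MS,BVO,BCH}, whose charts are the maps admitting an AAT. It
says that a chart at the origin in which the maps $u\mapsto\gamma u$ are Nash also makes addition Nash. Its proof needs a passage from
algebraic to rational relations (Lemma \ref{rational}), which plays the role of the rational addition theorem of \cite{BVO}.

\section{The Rigidity Theorem.}

Let $n\geq3$. We write $b_1,\ldots,b_n$ for the standard basis and $e_{ij}(s)$ for the elementary matrix $u\mapsto u+su_jb_i$.
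\emph{We replace $\Gamma$ by a finite index subgroup whenever convenient, and $N$ denotes a sufficiently divisible positive integer.} We
may also conjugate $\Gamma$ in $\mathrm{GL}_n(\QQ)$ and apply $\gamma\mapsto{}^t\gamma^{-1}$, since this does not affect the conclusion of
the theorem. We use the following known facts.
\begin{enumerate}
\item[(G1)] $\Gamma$ has property (T). In particular it is finitely generated and has finite abelianization \cite{Margulis}.
\item[(G2)] The matrices $e_{ij}(N)$ generate a finite index subgroup \cite{BMS,Tits}.
\item[(G3)] A homomorphism from $\Gamma$ to a complex linear algebraic group agrees on a finite index subgroup with a morphism of
algebraic groups defined on $\SL_n(\CC)$ \cite{BMS,Margulis}.
\item[(G4)] A birational action of a group with property (T) is conjugate to an action by automorphisms of a variety, not necessarily
complete \cite{Cornulier,LU}.
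\end{enumerate}
The smooth locus is invariant, and a normal variety has finitely many maximal quasi-projective open subsets \cite{Benoist}. So by (G4)
\emph{we assume that $X$ is smooth and quasi-projective and that $\Gamma$ acts by automorphisms.} We also assume that no finite index
subgroup acts trivially, as otherwise $(1)$ holds. Let $K:=\CC(X)$.

We will compare $X$ with the following $\SL_n$-varieties $M$ of dimension $n$, each with a base point $z$.
\begin{enumerate}
\item[(V)] $M=\CC^n\setminus\{0\}$ and $z=b_1$.
\item[(P)] $M=\PP^{n-1}\times\CC$, with trivial action on the last coordinate $t$, and $z=([b_1],0)$.
\item[(F)] $n=3$, $M$ is the variety of complete flags and $z$ is the standard flag.
\item[(Q)] $n=4$, $M$ is the Grassmannian of planes and $z=\langle b_1,b_2\rangle$.
\end{enumerate}
The list comes from a classical fact.

\begin{lemma}\label{subalgebras}
Up to an automorphism of $\slf_n(\CC)$, a proper subalgebra $\mathfrak h$ of codimension at most $n$ is the stabilizer of $z$ in one of
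the four models.
\end{lemma}
\begin{proof}
The traceless matrices of rank at most $1$ form a cone of dimension $2n-2>n$, so $\mathfrak h$ contains a matrix of rank $1$. The only
proper irreducible subalgebra containing such a matrix is $\mathfrak{sp}_n$ (\'E.~Cartan, see \cite{GQS}), whose codimension exceeds $n$.
Hence $\mathfrak h$ preserves a subspace of some dimension $k$, with $0<k(n-k)\leq n$. Either we are in case (Q) or, up to duality, $k=1$.
Then $\mathfrak h$ has codimension at most $1$ in $\mathfrak{gl}_{n-1}\ltimes\CC^{n-1}$. It contains $\CC^{n-1}$, since otherwise it would
cut out on it a $\mathfrak{gl}_{n-1}$-invariant hyperplane. The subalgebras of $\mathfrak{gl}_{n-1}$ of codimension at most $1$ are
$\mathfrak{gl}_{n-1}$, $\slf_{n-1}$ and, if $n=3$, the Borel subalgebras. They give (P), (V) and (F).
\end{proof}

The next lemma is an instance of the method of \cite{CX}, which rests on the $p$-adic interpolation of iterates due to J.~Bell and
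B.~Poonen (see \cite{Poonen}).

\begin{lemma}\label{chart}
There are a prime $p$, a field isomorphism $\CC\cong\CC_p$, a model $M$, a $\Gamma$-stable closed $p$-adic polydisc $D\subset M$ centred
at $z$, and a $\Gamma$-equivariant open rigid analytic embedding $D\to X$.
\end{lemma}
\begin{proof}
The variety $X$, one of its points and the action of $\Gamma$ are defined over a finitely generated ring $R\subset\CC$, over which we may
take $X$ smooth. By \cite{Cassels}, $R$ embeds in $\ZZ_p$ for some $p\geq3$, and the embedding extends to an isomorphism $\CC\cong\CC_p$.
We may assume that $\Gamma$ acts trivially on the finite set $X(\ZZ/p^2)$. In coordinates $y$ on the residue disc of our point, each
$\gamma\in\Gamma$ is a series $a+By+\cdots$ over $\ZZ_p$, with $a\equiv0 \bmod p^2$ and $B\equiv I \bmod p$. In the coordinates $x=y/p$ it
is a restricted power series congruent to the identity modulo $p$. So $\gamma$ acts on the Tate algebra $\QQ_p\langle x\rangle$ by an
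operator with $\|\gamma-1\|\leq 1/p$. Its logarithm converges to a bounded derivation, and $\exp(s\log\gamma)$, $s\in\ZZ_p$, interpolates
the powers of $\gamma$.

Let $\xi_{ij}$ be $1/N$ times the derivation attached to $e_{ij}(N)$. The commutator relations between the $e_{ij}(Ns)$ extend by
continuity to $s\in\ZZ_p$. Differentiating them we get $[\xi_{ij},\xi_{jk}]=\xi_{ik}$ for distinct $i,j,k$, and $[\xi_{ij},\xi_{kl}]=0$ for
$j\neq k$, $i\neq l$. These relations present a perfect central extension of $\slf_n(\QQ_p)$ \cite{KL}, which by Whitehead's lemma is
$\slf_n(\QQ_p)$ itself. By the Campbell--Hausdorff formula, the resulting representation integrates to an analytic action of an open
subgroup of $\SL_n(\ZZ_p)$ on $\ZZ_p^n$. After enlarging $N$, this action agrees with the given one on the $e_{ij}(N)$, hence by (G2) on a
finite index subgroup of $\Gamma$. In particular the $\xi_{ij}$ are not all zero.

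Take $x\in\ZZ_p^n$ with orbit of maximal dimension, and apply Lemma \ref{subalgebras} to the Lie algebra of its stabilizer. The subspaces
that this algebra preserves are unique in each dimension, so they are defined over $\QQ_p$. In cases (V), (F) and (Q) the orbit is open,
and the two orbit maps identify a neighbourhood of $x$ with an open subset of $M(\QQ_p)$. In case (P) all nearby stabilizers are
stabilizers of lines. These lines define an equivariant analytic map to $\PP^{n-1}$, and together with a local first integral $t$ of the
orbits it gives the identification. Finally, $M(\QQ)$ is dense in $M(\QQ_p)$. So after conjugating in $\SL_n(\QQ)$, and translating $t$ in
case (P), the open set contains $z$. Any small polydisc centred at $z$ will do.
\end{proof}

From now on we identify $\CC$ with $\CC_p$ and regard $D$ as a subset of both $M$ and $X$. The field $\TT$ of meromorphic functions on $D$
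contains $K$ and $\CC(M)$ as $\Gamma$-stable subfields. We will use three remarks repeatedly.
\begin{enumerate}
\item[(a)] Elements of $\TT$ which are algebraic over $K$ are algebraically dependent over $\CC$ if and only if their differentials are
linearly dependent. This is because $D$ is open in $X$.
\item[(b)] A function, tensor, hypersurface, subbundle or finite dimensional space of sections on $D$ which is invariant under $e_{ij}(N)$
is invariant under the corresponding vector field, because $\ZZ$ is dense in $\ZZ_p$.
\item[(c)] A smaller polydisc centred at a $\QQ_p$-point is stable under a finite index subgroup. So we may shrink $D$ around a general
$\QQ_p$-point once $z$ is no longer needed.
\end{enumerate}

Let $U$ be the group of upper unitriangular matrices; it fixes $z$. Put $r:=n-1$ in cases (V), (P) and (F), and $r:=2$ in case (Q). Let
$\Sigma$ be the copy of $\SL_2$ in rows and columns $r,r+1$, and let $\Delta$ be the group of matrices in $U$ whose $(r,r+1)$ entry is $0$.
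It is normalized by $U$ and by $\Sigma$. We write $U_\Gamma$, $\Sigma_\Gamma$, $\Delta_\Gamma$ for the intersections with $\Gamma$. The
first three models project onto $\PP^{n-1}$, with coordinates $[u_1:\cdots:u_n]$, and the last one has Pl\"ucker coordinates $p_{ij}$. Let
\[
\theta:=u_n/u_{n-1}\ \text{ in cases (V), (P), (F)},\qquad \theta:=p_{34}/p_{24}\ \text{ in case (Q)}.
\]
The function $\theta$ is $\Delta$-invariant, and $\Sigma$ acts on it by M\"obius maps. Near a general point, the $\Delta$-invariant
functions are the functions of
\begin{equation}\label{invariants}
(u_{n-1},u_n)\ \text{ in (V)},\qquad (\theta,t)\ \text{ in (P)},\qquad \theta\ \text{ in (F) and (Q)}.
\end{equation}
For the last two cases, note that $U$ has an open orbit and that $\Delta$ has codimension $1$ in $U$. Let $H\subset D$ be the irreducible
hypersurface $u_n=0$, or $p_{34}=0$ in case (Q).

\begin{lemma}\label{hypersurface}
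The Zariski closure $S$ of $H$ in $X$ is a hypersurface, possibly after applying duality in case {\rm(F)}.
\end{lemma}
\begin{proof}
In cases (V) and (P), $H$ is fixed pointwise by $e_{1n}(N)$, which acts non-trivially on $X$. So consider cases (F) and (Q). The fixed set
of $\Delta$ in $M$ is a projective line $C_0$ through $z$, homogeneous under $\Sigma$. It consists of the flags whose line is
$\langle b_1\rangle$, or of the planes between $\langle b_1\rangle$ and $\langle b_1,b_2,b_3\rangle$. Its normal bundle $\mathcal N_0$ is
$\OO^2$ in case (F) and $\OO(1)^2\oplus\OO$ in case (Q). The fixed set of $\Delta_\Gamma$ in $X$ is algebraic and meets $D$ in $C_0\cap D$.
Hence the Zariski closure $C$ of $C_0\cap D$ in $X$ is an irreducible curve, stable under $U_\Gamma$ and $\Sigma_\Gamma$.

We first show that $C$ is a smooth complete rational curve. The group $\Sigma_\Gamma$ contains a non-abelian free group acting faithfully
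on $C$, so the smooth completion of $C$ is $\PP^1$. Restrict a coordinate of this $\PP^1$ to $C_0\cap D$. Its Schwarzian derivative, with
respect to a coordinate of $C_0$, is a $\Sigma_\Gamma$-invariant quadratic differential. By (b) it is $\slf_2$-invariant, hence zero. So
the two coordinates differ by a M\"obius map, which identifies the smooth completion of $C$ with $C_0$ equivariantly. Since $\Sigma_\Gamma$
has no finite orbit in $C_0$, the curve $C$ has neither singular nor missing points.

Next, we show that the normal bundle $\mathcal N$ of $C$ is isomorphic to $\mathcal N_0$. Take $k$ such that
$V:=H^0(C,\mathcal N\otimes T_C^{k})$ generates $\mathcal N\otimes T_C^{k}$. By restriction, $V$ is a space of sections of
$\mathcal N_0\otimes T_{C_0}^{k}$ over $C_0\cap D$. By (b) it is an $\slf_2$-module, hence a $\Sigma$-module. Evaluation at $z$ is onto,
and it is equivariant for the stabilizer of $z$ in $\Sigma$, which is connected. It therefore extends to a surjection of homogeneous
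bundles $V\otimes\OO\to\mathcal N_0\otimes T_{C_0}^{k}$, which by equivariance is the evaluation map near $z$. Its kernel and the kernel of
$V\otimes\OO\to\mathcal N\otimes T_C^{k}$ are algebraic subbundles that agree near $z$. So they are equal, and
$\mathcal N\cong\mathcal N_0$.

Now we deform $C$ inside $X$. In case (Q) we have $h^0(\mathcal N(-z))=2$ and $h^1(\mathcal N(-z))=0$, and the sections of $\mathcal N(-z)$
span a subsheaf of rank $2$. So the deformations of $C$ through $z$ form a family which is smooth of dimension $2$ at $[C]$ and sweeps out
a hypersurface. In case (F) the Hilbert scheme is smooth of dimension $2$ at $[C]$, and the universal family is \'etale over $X$ along $C$.
The common fixed set of $e_{13}(N)$ and $e_{23}(N)$ gives a second $U_\Gamma$-stable curve $C'\neq C$ through $z$. The deformations of $C$
that meet $C'$ form a family of dimension $1$ at $[C]$, and each of its finitely many components through $[C]$ sweeps out a surface.

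In both cases we obtain an algebraic hypersurface through $z$, stable under a finite index subgroup of $U_\Gamma$. By (b), its trace on $D$
is tangent to the vector fields of $U$, so it misses the open orbit of $U$. The complement of this orbit in $D$ is $H$ in case (Q). In case
(F) it is the union of $H$ and a second Schubert surface. These two surfaces are exchanged by the automorphism
$\gamma\mapsto w\,{}^t\gamma^{-1}w^{-1}$, where $w$ is the antidiagonal permutation matrix, and this automorphism preserves $U$.
\end{proof}

We now turn hypersurfaces into functions. The principle is due to J.-P.~Jouanolou for foliations and to S.~Cantat \cite{Cantat} for a
single map.

\begin{lemma}\label{function}
Some $f\in K$ is invariant under $\Delta_\Gamma$ but under no finite index subgroup of $\Sigma_\Gamma$.
\end{lemma}
\begin{proof}
For $c\in N\ZZ$, let $S_c:=e_{r+1,r}(c)S$. It is the Zariski closure of the hypersurface $\theta=c$ of $D$, so it is irreducible and
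$\Delta_\Gamma$-stable. An algebraic hypersurface has finitely many components in $D$, hence $c\mapsto S_c$ is finite-to-one.

Let $k$ be a finitely generated field over which $X$, $S$ and the action are defined. The groups $\mathrm{Pic}(X_k)$ and $\OO(X_k)^*/k^*$
are finitely generated \cite[Ch.~2, \S7]{Lang}. Hence the functions $f\in k(X)^*$ whose divisor is a combination of the $S_c$ form, modulo
$k^*$, a group of infinite rank. For such $f$ and for $\delta\in\Delta_\Gamma$, the quotient $(f\circ\delta)/f$ is a unit. Since
$\Delta_\Gamma$ is finitely generated, there is an $f$ with non-zero divisor for which all these quotients are constants $\chi(\delta)$.

Write $f$ as a quotient of two power series at $z$, and let $f_0$ be the quotient of their initial forms, a rational function on $T_zX$.
Then $f_0\circ d_z\delta=\chi(\delta)f_0$. In lowest terms, the numerator and the denominator of $f_0$ are eigenvectors of $d_z\delta$.
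The map $d_z\delta$ is unipotent, as one sees in $M$, so $\chi(\delta)=1$. Finally, each $S_c$ has an infinite $\Sigma_\Gamma$-orbit, so
the same holds for the divisor of $f$.
\end{proof}

\begin{lemma}\label{dichotomy}
After shrinking $D$, one of the following holds.
\begin{enumerate}
\item[(i)] $\theta$ is algebraic over $K$.
\item[(ii)] We are in case {\rm(V)}, and $h(u_n)$ is algebraic over $K$ for some analytic function $h$ of one variable with nowhere
vanishing derivative.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be the field of $\Delta_\Gamma$-invariants of $K$. It is finitely generated and $\Sigma_\Gamma$-stable. By Lemma \ref{function},
(a) and \eqref{invariants}, its transcendence degree is $1$ or $2$.

Suppose that it is $1$. The level sets of the function $f$ of Lemma \ref{function} then form an $\slf_2$-invariant foliation. The only
invariant line field on the $(u_{n-1},u_n)$-plane is the radial one. The only ones on the $(\theta,t)$-plane are the two coordinate
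directions, and $f$ is not a function of $t$. So in all four cases $E$ consists of functions of $\theta$.

Suppose that it is $2$, so that we are in case (V) or (P). Write $(a,w)$ for $(u_{n-1},u_n)$ or $(\theta,t)$, respectively. Take
independent $f_1(a,w),f_2(a,w)\in E$. The matrix $e_{n-1,1}(N)$ fixes $w$ and transforms $a$ into a function $a'$ such that $a,a',w$ are
independent. The four functions $f_i(a,w)$, $f_i(a',w)$ lie in $K$ and depend on three variables. By (a), there is a polynomial $P\neq0$
with
\[
P\big(f_1(a,w),f_2(a,w),f_1(a',w),f_2(a',w)\big)=0.
\]
We may assume that $f_2$ depends on its first variable. Localize at a general point, let $c$ be the value of $f_2(a',w)$ there, and solve
$f_2(a',w)=c$ as $a'=\alpha(w)$. The function $h(w):=f_1(\alpha(w),w)$ has non-zero derivative, and
\[
P\big(f_1(a,w),f_2(a,w),h(w),c\big)=0.
\]
As $c$ is general and $f_1,f_2$ are algebraically independent, this is a non-trivial equation for $h(w)$ over $E$. In case (V) we have
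obtained (ii).

In the remaining situations, let $E':=E$ and $k:=\CC$ if the transcendence degree is $1$. If it is $2$, let $E':=E(h(t))$ and let $k$ be
the algebraic closure of $\CC(h(t))$ in $E'$. Then $E'$ is the function field of a curve over $k$, on which a non-abelian free subgroup of
$\Sigma_\Gamma$ acts faithfully. So the curve has genus $0$, and $E'=k(g)$ by Tsen's theorem. Each $\sigma\in\Sigma_\Gamma$ transforms $g$
by some $m_\sigma\in\mathrm{PGL}_2(k)$. As in Lemma \ref{hypersurface}, the Schwarzian derivative of $g$ with respect to $\theta$ vanishes.
Hence $g=m(\theta)$ for a M\"obius map $m$ whose coefficients are constants or functions of $t$. The map $m$ conjugates the standard action
of $\Sigma_\Gamma$ to $\sigma\mapsto m_\sigma$. The standard action has trivial centralizer, so $m$ is the only such map over any extension
field. Therefore $m$ is defined over $k$, and $\theta\in E'$. This is (i).
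\end{proof}

The addition theorem appears in the second case.

\begin{lemma}\label{AAT}
In case {\rm(ii)} of Lemma \ref{dichotomy}, after shrinking $D$, there are a connected algebraic group $G$ of dimension $1$ and a
$\Gamma$-stable field $L\subset\TT$ such that $L$ is equivariantly isomorphic to $\CC(G^n)$ and $KL$ is finite over both $K$ and $L$.
\end{lemma}
\begin{proof}
The algebraic closure of $K$ in $\TT$ is $\Gamma$-stable. With $x:=u_n$ and $y:=u_n+Nu_1$, it therefore contains $h(x)$, $h(y)$ and
$h(2y-x)=h(u_n+2Nu_1)$. By (a), these three functions satisfy a non-trivial polynomial relation. By the identity principle, the relation
holds for all $x,y$ in the disc on which $h$ is defined. Let $c$ be the value of $u_n$ at the centre of $D$, and put
$\psi(s):=h(c+s)-h(c)$. Since $\psi'(0)\neq0$, we get
\[
\psi(2y-x)=Q(\psi(x),\psi(y))
\]
for an algebraic power series $Q$. In particular $\psi(-x)=Q(\psi(x),0)$ and $\psi(2y)=Q(0,\psi(y))$. Algebraic power series are closed
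under composition and compositional inverse, and $x+y=2(y/2)-(-x)$. Hence
\[
\psi(x+y)=Q_1(\psi(x),\psi(y))
\]
for an algebraic power series $Q_1$. Differentiating at $y=0$ gives $\psi'=\psi'(0)\,\partial_2Q_1(\psi,0)$. Algebraic series converge for
the usual absolute value of $\CC$, so by Cauchy's theorem $\psi$ does too. Thus $\psi\in\MM_1$ admits an AAT.

By Weierstrass' theorem, $\psi$ is algebraic over $\{g\circ\exp_G : g\in\CC(G)\}$, where $G$ is $\CC$, $\CC^*$ or an elliptic curve, with a
suitable identification of its Lie algebra with $\CC$. This is a statement about formal series, and $\exp_G$ also converges $p$-adically
near $0$. Put $y_n:=u_n$ and $y_j:=u_n+Nu_j$ for $j<n$. Shrinking $D$ and enlarging $N$, we may assume that each $\exp_G(y_j-c)$ is defined
on $D$. The $h(y_j)$ are independent and algebraic over $K$. So the field generated by the coordinates of the points $\exp_G(y_j-c)$ has
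the same algebraic closure as $K$.

For a sufficiently divisible integer $m$, the map
\[
D\to G^n,\qquad u\mapsto(\exp_G(mu_1),\ldots,\exp_G(mu_n))
\]
is defined and $\Gamma$-equivariant. Let $L$ be the pull-back of $\CC(G^n)$. The $y_j$ are independent linear forms with integer
coefficients, and $\exp_G(my_j)$ is a translate of the $m$-th multiple of $\exp_G(y_j-c)$. Hence $L$ and $K$ have the same algebraic
closure.
\end{proof}

Two more lemmas are needed to return from these fields to $X$.

\begin{lemma}\label{covers}
Let $G$ be a connected algebraic group of dimension $1$. Every proper closed $\Gamma$-stable subset of $G^n$ is finite. If each
$\gamma\in\Gamma$ extends to an automorphism of a finite extension $L'$ of $\CC(G^n)$, then $L'=\CC(A)$ for an isogeny $A\to G^n$.
\end{lemma}
\begin{proof}
Suppose that a closed stable set $Z$ contains a point $x$ with a coordinate $x_j$ of infinite order. The multiples of $Nx_j$ are Zariski
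dense in $G$. Applying the $e_{ij}(N)$, $i\neq j$, we see that $Z$ contains all points whose $j$-th coordinate is $x_j$. Repeating this with
another index gives $Z=G^n$. So a proper $Z$ consists of torsion points; it is countable, hence finite.

The branch locus of the normalization of $G^n$ in $L'$ is stable, hence finite, hence empty by purity. In characteristic $0$, a connected
finite \'etale cover of a commutative algebraic group is an isogeny, once an origin is chosen.
\end{proof}

\begin{lemma}\label{projective}
Suppose that $\Gamma$ acts birationally on a variety $Y$ of dimension $n$, and that $\pi:Y\dashrightarrow\PP^{n-1}$ is dominant and
equivariant for the standard action on $\PP^{n-1}$. Then conclusion $(1)$ of Theorem \ref{T1} holds for $Y$.
\end{lemma}
\begin{proof}
By (G4), and after removing a closed stable set, we may assume that $\Gamma$ acts by automorphisms and that $\pi$ is a smooth morphism. The
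space $\PP^{n-1}$ has no non-empty proper closed stable subset. So the algebraic closure of $\CC(\PP^{n-1})$ in $\CC(Y)$ is unramified over
$\PP^{n-1}$, hence equal to $\CC(\PP^{n-1})$. Thus, over a dense open set $B$, the variety $Y$ is open and fibrewise dense in a smooth
projective family of connected curves. Such a completion is unique: two of them are isomorphic in codimension $1$, and a horizontal prime
divisor is relatively ample on both. The sets $\gamma B$ cover $\PP^{n-1}$, so the completions glue to a smooth projective family
$\overline Y\to\PP^{n-1}$ on which $\Gamma$ acts.

The base is simply connected. By the Leray spectral sequence, $H^2(\overline Y,\QQ)$ is an extension of $H^2$ of a fibre by
$H^2(\PP^{n-1},\QQ)$. The group $\Gamma$ acts trivially on these two lines, hence by (G1) on $H^2(\overline Y,\QQ)$. It thus fixes an ample
class, so a finite index subgroup lies in the algebraic group $\mathrm{Aut}^0(\overline Y)$. By (G1) and Chevalley's theorem we may assume
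that it lies in a linear algebraic subgroup, and (G3) applies.
\end{proof}

\begin{proof}[Proof of the Rigidity Theorem]
We first note that $(1)$ holds for $K$ if it holds for a $\Gamma$-stable finite extension $K'$. Indeed, for $f\in K$, the translate of $f$
by the generic element of $\SL_n$ lies in $K'(\SL_n)=K'\otimes_KK(\SL_n)$. Expand it in a basis of $K'/K$ containing $1$. The coefficients
of the other basis elements vanish on a Zariski dense subset of $\SL_n$, because $K$ is $\Gamma$-stable. So they vanish, and the rational
action descends.

Suppose that we are in case (i) of Lemma \ref{dichotomy}. Let $M'$ be the Grassmannian in case (Q), and $\PP^{n-1}$ otherwise. The functions
$\theta\circ\gamma$, $\gamma\in\Gamma$, lie in $\CC(M')$ and are algebraic over $K$. By Zariski density of $\Gamma$, their differentials
span an $\SL_n$-invariant subbundle of the cotangent bundle of $M'$. This homogeneous bundle is irreducible, so $\CC(M')$ is algebraic over
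$K$. Hence $K':=K\,\CC(M')$ is a $\Gamma$-stable finite extension of $K$. If $M'=\PP^{n-1}$, then $(1)$ holds for $K'$ by Lemma
\ref{projective}. In case (Q), $K'$ is finite over $\CC(M')$, with a stable and hence empty branch locus. As $M'$ is simply connected,
$K'=\CC(M')$ and $(1)$ holds again.

Suppose that we are in case (ii), and take $G$ and $L$ as in Lemma \ref{AAT}. If $G=\CC$, then $KL=L$ by Lemma \ref{covers}, and $(1)$
holds. So let $G$ be $\CC^*$ or an elliptic curve, and let $L'$ be the Galois closure of $KL$ over $K$. Each $\gamma\in\Gamma$ extends from
$KL$ to $L'$. By Lemma \ref{covers}, $L'=\CC(A)$ for an isogeny $A\to G^n$. The extensions act regularly on $A$, which is the normalization
of $G^n$ in $L'$, and they permute the finite fibre over the origin. Those fixing the origin of $A$ are group automorphisms. They map
isomorphically onto a finite index subgroup of $\Gamma$, because a non-trivial deck transformation has no fixed point. So we may assume
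that $\Gamma$ acts linearly on $A$ and that the inclusion $K\subset\CC(A)$ is equivariant.

The finite group $\Phi:=\Gal(L'/K)$ is normalized by $\Gamma$, and we may assume that it is centralized. The indeterminacy locus of
$g\in\Phi$, as a rational map $A\dashrightarrow A$, is then $\Gamma$-stable, hence finite by Lemma \ref{covers}. For a map from a smooth
variety to an algebraic group this locus has pure codimension $1$ (Weil), so it is empty. As $A$ is a torus or an abelian variety, $g$ is a
group automorphism followed by a translation. Its linear part commutes with $\Gamma$, so it is a scalar.

Dividing $A$ by the translations in $\Phi$, we may assume that $\Phi$ embeds in $\CC^*$ and so is cyclic. If $\Phi\neq1$ and $\zeta$ is the
linear part of a generator, then $\zeta-1$ is an isogeny. So the fixed set of $\Phi$ is finite and non-empty. A finite index subgroup of
$\Gamma$ fixes it pointwise, and we take one of its points as the origin. Then $X$ is equivariantly birational to $A/\Phi$, with a Kummer
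action.
\end{proof}

Corollary \ref{C2} requires the following lemma. It is a version for fields of a theorem of Y.~Shalom and G.~Willis \cite{SW}, and we
follow their use of bounded generation. The computation for one automorphism is that of \cite{Willis,CH}.

\begin{lemma}\label{rational}
Let $\Gamma$ act by $\CC$-automorphisms on a field $\Omega$ of finite transcendence degree over $\CC$. Then $\Omega$ is algebraic over a
finitely generated $\Gamma$-stable subfield.
\end{lemma}
\begin{proof}
Take a finitely generated $F\subset\Omega$ with $\Omega/F$ algebraic, and let $d(\gamma):=[F\,\gamma F:F]$. This function is
submultiplicative, and changing $F$ changes it by a bounded factor. We claim that it is bounded. We may assume that $\Gamma$ is normal in
$\SL_n(\ZZ)$.

Let $e$ be a conjugate in $\SL_n(\ZZ)$ of some $e_{ij}(\pm N)$, and put $F_k:=e^kF$. The degrees $[F_0\cdots F_{k+1}:F_0\cdots F_k]$ do not
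increase with $k$. Replacing $F$ by some $F_0\cdots F_k$, we may assume that all of them equal $d(e)$. Then $F_{i}\cdots F_j$ and
$F_j\cdots F_l$ are linearly disjoint over $F_j$ whenever $i\leq j\leq l$. For $a_k:=[F_{-1}F_0F_k:F_{-1}F_k]$, $k\geq 1$, this gives
\begin{gather*}
a_k\,d(e^{k+1})=[F_{-1}F_0F_k:F_{-1}]=d(e)\,d(e^k),\\
a_k=[F_{-1}F_0F_kF_{k+1}:F_{-1}F_kF_{k+1}]\leq a_{k+1}\leq d(e).
\end{gather*}
So $d(e^{k+1})/d(e^k)$ is eventually constant. On the other hand, $e^{Nk^2}$ is the commutator of the $k$-th powers of two fixed elements
of $\Gamma$, so $\log d(e^{Nk^2})=O(k)$. Hence the constant is at most $1$, and $d$ is bounded on the positive powers of $e$.

Every element of $\SL_n(\ZZ)$ is a product of a bounded number of elementary matrices \cite{CK}. Dividing their entries by $N$ with
remainder, we write every element of $\Gamma$ as a product of a bounded number of powers of finitely many such $e$, times an element of a
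finite set. This proves the claim.

Let $\widetilde\Gamma$ be the group of all extensions of elements of $\Gamma$ to an algebraic closure $\overline\Omega$, and let
$W:=\Gal(\overline\Omega/F)$. The indices $[W:W\cap gWg^{-1}]$, $g\in\widetilde\Gamma$, are bounded. By the theorem of Schlichting and
Bergman--Lenstra \cite{BL}, this implies that $\widetilde\Gamma$ normalizes a subgroup commensurable with $W$. Its fixed field $F'$ is
finitely generated and $\widetilde\Gamma$-stable, and $\overline\Omega/F'$ is algebraic. The group
$\Gal(\overline\Omega/\Omega)\subset\widetilde\Gamma$ acts on $F'$ through a finite quotient, so $F'\cap\Omega$ is as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
The algebraic closure of $\CC(\phi)$ in $\MM_n$ is $\Gamma$-stable. By Lemma \ref{rational}, it is algebraic over a $\Gamma$-stable
function field $\CC(X)$. The inclusion $\CC(X)\subset\MM_n$ is given by an equivariant meromorphic germ $\Psi:(\CC^n,0)\dashrightarrow X$
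of generic rank $n$. We apply Theorem \ref{T1} to $X$.

In case $(1)$ we may assume that $\SL_n(\CC)$ acts regularly, by Weil's regularization theorem. We have
$\Psi(e_{ij}(s)u)=e_{ij}(s)\Psi(u)$ for $s\in N\ZZ$. After clearing denominators, this is an identity between power series in $u$ whose
coefficients are polynomials in $s$. So it holds for all $s\in\CC$. Hence $\Psi(gu^0)=g\Psi(u^0)$ for a general point $u^0$ and all $g$
near the identity. Thus $\Psi$ is an algebraic map, and $\phi$ is algebraic over $\CC(u_1,\ldots,u_n)$.

In case $(2)$ we take $X=A/\mu$. Let $\omega$ be the Maurer--Cartan form of $A$. It takes values in the Lie algebra $\mathfrak a$, which is
the standard representation of $\SL_n$ or its dual. The tensor power $\omega^{\otimes|\mu|}$ descends to $X$, and its pull-back by $\Psi$
is $\Gamma$-equivariant. By the same polynomial argument it is $\slf_n$-equivariant. Near a general point, lift $\Psi$ to
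$\exp_A\circ\, w$, where $w$ is a local biholomorphism with values in $\mathfrak a$. Then $dw$ is $\slf_n$-equivariant. As
$H^1(\slf_n,\mathfrak a)=0$, so is $w-w_0$ for some constant $w_0$. Hence $w(u)-w_0$ is annihilated by the stabilizer of $u$. Since
$n\geq3$, this excludes the dual representation and gives $w(u)-w_0=\lambda u$, where $\lambda$ is invariant and so is a non-zero constant.
It follows that $\phi$ is algebraic over the coordinates of the points $\exp_G(\lambda u_i)$. The relations hold on an open set, hence in
$\MM_n$.

In both cases $\phi$ is algebraic over $\CC(f(u_1),\ldots,f(u_n))$, with $f$ as in \eqref{list}. The map $(f(u_1),\ldots,f(u_n))$ admits an
AAT and the $\phi_i$ are algebraically independent, so $\phi$ admits an AAT by \cite[Lemma 4]{BVO}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
Suppose that there is an equivariant birational map $q:A/\mu\dashrightarrow\CC^n$ from a Kummer action. By Lemma \ref{covers}, the induced
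map on $A$ is regular off a finite set, hence everywhere. In particular $A$ is a torus. By the same lemma $q$ is quasi-finite, so it is an
open embedding by Zariski's main theorem. Then $A/\mu$ is smooth, which forces $\mu=1$. A non-trivial character of $A$ has a zero or a pole
along some component of $\CC^n\setminus A$. The order along this component is a non-zero linear form on the character lattice, fixed by a
finite index subgroup of $\Gamma$. This is impossible.

So $(1)$ holds, and the elements of $\Gamma$ have bounded degree. The translates of the coordinate functions then span a finite dimensional
space, which defines an equivariant closed embedding of $\CC^n$ in its dual. By (G3) and Zariski density, the action of a finite index
subgroup extends to a regular action of $\SL_n(\CC)$ on $\CC^n$. If this action is not trivial, then by Lemma \ref{subalgebras} it has an
open orbit, since $\CC^n$ contains no $\PP^{n-1}$. So all invariant polynomials are constant. By Luna's slice theorem \cite{Luna}, $\CC^n$
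is then a homogeneous vector bundle over its unique closed orbit. That orbit is affine, homogeneous and contractible, hence a point, and
the action is linear.
\end{proof}

\end{document}
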